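\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\Prob}{\mathbb P}

\title{\Large A Phase Transition for Random Group Actions\\ on $\CAT$ Square Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\exp(L^{1/3+o(1)})$ is the number of random relators of length $L$ needed to prevent a group from acting properly on a $\CAT$ square complex. With fewer relators, and in particular in the few-relator model, a random group is the fundamental group of a compact nonpositively curved square complex. With more relators, in every action on a $\CAT$ square complex some nontrivial word of bounded length fixes a point.
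\end{abstract}

\section{Introduction}

Fix a set $S$ of $n\geq2$ generators and let $F$ be the free group on $S$. A \emph{random group with $m$ relators of length $L$} is a group $G=\langle S\mid r_1,\ldots,r_m\rangle$, where the $r_i$ are independent, uniformly random reduced words of length $L$ and $m=m(L)$. A property holds \emph{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $L\to\infty$. Constant $m$ gives the \emph{few-relator model} of generic finitely presented groups \cite{AO}, and $m=\lfloor(2n-1)^{dL}\rfloor$ gives Gromov's model at density $d$ \cite{Gromov}.

Random groups with few relators satisfy $C'(1/6)$, so by a theorem of Wise \cite{Wise} they act properly and cocompactly on $\CAT$ cube complexes. Ollivier and Wise \cite{OW} extended this to densities $d<\frac16$. There are cubical actions without a global fixed point for $d<\frac14$ by work of Ashcroft \cite{Ashcroft}, while Oppenheim \cite{Oppenheim} has proved property (T) for $d>\frac14$. In Wise's complex each relator spans a cube of dimension about $L/2$, and one would like to know how much of this dimension is necessary.

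The known results point towards large dimension. Jankiewicz \cite{Jankiewicz} found $C'(1/6)$ groups of arbitrarily large cubical dimension. At every positive density, random groups have a global fixed point on trees by Dahmani, Guirardel and Przytycki \cite{DGP}, and on square complexes when $n\geq7$ by Munro \cite{Munro1}. Munro \cite{Munro2} later treated every fixed dimension, for $n$ large enough, and asked what happens in the few-relator model. We show that in this model dimension two suffices, and we locate the point at which it stops sufficing.

\begin{mtheorem}
There is an absolute constant $C_0$ with the following property. Fix $n\geq2$ and let $G$ be a random group with $m\geq1$ relators of length $L$.
\begin{enumerate}
\item If $\log m\leq L^{1/3}(\log L)^{-9}$, then w.o.p.\ $G$ acts freely and cocompactly on a $\CAT$ square complex.
\item If $\log m\geq L^{1/3}(\log L)^{9}$, then w.o.p.\ in every action of $G$ on a $\CAT$ square complex some nontrivial reduced word of length at most $C_0$ fixes a point. If moreover $m\leq(2n-1)^{L/20}$, then w.o.p.\ $G$ does not act properly on any $\CAT$ square complex.
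\end{enumerate}
\end{mtheorem}

In particular, generic finitely presented groups, including generic one-relator groups, have cubical dimension at most two. We do not know whether the threshold is the same for proper actions in each fixed dimension greater than two.

Here is an informal account of the exponent. To tile a relator by squares we must give it corners. A change of basis makes one turn of the rose as rare as we like, say of frequency $f$, and we place the corners at this turn. Every relator has corners if $Lf\gtrsim\log m$. Relators with a common corner must share squares until they diverge, which takes about $\log m$ letters. Along this stretch the link condition excludes each \emph{half} of the word producing the rare turn, and halves have frequency $\sqrt f$. Thus we need $\sqrt f\log m\lesssim1$, and the two conditions are compatible when $(\log m)^3\lesssim L$. The proof of the second part finds the same square root in an arbitrary action.

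As in \cite{DGP,Munro1}, the second part is proved by associating to each action a large language of words acting nontrivially, and bounding the number of languages that arise. To construct the language we use disjoint halfspaces and condition on the future of the word, an idea borrowed from Gou\"ezel's pivotal times \cite{Gouezel}. The halfspaces come from a lemma in the spirit of the uniform growth results of Kar and Sageev \cite{KS} and of Gupta, Jankiewicz and Ng \cite{GJN}.

Section 2 fixes notation. In Section 3 we fill polygons with prescribed corners, and in Section 4 we use the fillings to build square complexes. Section 5 produces the disjoint halfspaces. In Section 6 we construct the languages and finish the proof of the Main Theorem.

\section{Cube complexes and Words}

\subsection{Cube complexes}

We refer to \cite{BH,Sageev} for background. A square complex is nonpositively curved if every cycle in every vertex link has length at least $2\pi$, where corners of squares have length $\pi/2$.

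Let $X$ be a $\CAT$ cube complex of dimension at most $k$. We write $d(x,y)$ for the combinatorial metric and $|x-y|$ for the $\CAT$ metric, so that $|x-y|\leq d(x,y)\leq\sqrt k\,|x-y|$ on vertices. Halfspaces are regarded as sets of vertices. Two halfspaces, or their hyperplanes, \emph{cross} if all four intersections of the halfspaces and their complements are nonempty. Two halfspaces missing a common vertex either cross, are disjoint, or are nested, where equal halfspaces count as nested. Pairwise crossing hyperplanes have a common point, and there are at most $k$ of them. For a halfspace $J$, the distance $d(x,J)$ is the number of halfspaces containing $J$ and not $x$.

After subdividing $X$ we may assume that a given action is \emph{without inversions}: no element exchanges the two halfspaces of a hyperplane. Every element then either fixes a vertex or translates along a combinatorial geodesic \cite{Haglund}.

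\subsection{Random words}

Put $q=2n-1$ and fix two generators $a,b\in S$. The letters $c,C$ denote positive constants depending only on $n$, and $L$ is always assumed large. A random reduced word is a Markov chain, whether read forwards or backwards, in which each letter has conditional probability at most $1/q$.

A random reduced word is cyclically reduced with probability at least $\frac12$. Upper bounds on probabilities therefore pass to random cyclically reduced words at the cost of a factor $2$. These are invariant under rotation, so we may assume that the subwords under consideration do not run over the end of the word.

Write a random reduced word as $uru^{-1}$ with $r$ cyclically reduced. Then $\Prob(|u|\geq j)\leq q^{-j}$, and $r$ is uniformly distributed given $|u|$.

\begin{lemma}\label{lem:pieces}
Let $r_1,\ldots,r_m$ be independent, uniformly random cyclically reduced words of prescribed lengths in $[L/2,L]$, and let $M\leq L/8$. The probability that some word of length $M$ occurs at two different positions in the cyclic words $r_i^{\pm1}$ is at most $C(mL)^2q^{-M}$.
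\end{lemma}

\begin{proof}
Fix two positions and expose the letters in order. Each letter of the later occurrence is prescribed by an earlier letter. This includes overlapping occurrences, which must have the same orientation because a reduced word cannot overlap its inverse.
\end{proof}

\section{Filling polygons}

A \emph{tiled disc} is a disc tiled by squares of side $\frac12$, with total angle at least $2\pi$ at every interior vertex.

\begin{definition}
A \emph{marked polygon} is a circle of integer length on which some integer points are marked $+$ or $-$. A \emph{filling} is a tiled disc bounded by this circle whose angle is at least $\pi/2$ at the $+$ marks, at least $3\pi/2$ at the $-$ marks, and at least $\pi$ at all other boundary points.
\end{definition}

\begin{lemma}\label{lem:fill}
Suppose a marked polygon has length $\ell$, consecutive marks are at distance at most $D$, and the number $N$ of $-$ marks satisfies $N+1\leq\ell/(1000D)$. Then it has a filling.
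\end{lemma}

\begin{proof}
We remove the $-$ marks by the following move. Suppose that $p^*,y',y,p$ occur in this order, that $y',y$ are marked $+$, and that $p$ is the only $-$ mark on $[p^*,p]$. Suppose also that $[p^*,y']$ and $[y,p]$ have the same length $h$, and let $w$ be the length of $[y',y]$. Glue a $w\times h$ rectangle along these three arcs and replace them by its fourth side. Mark $p^*$ with $+$ and erase the mark at $p$. The new polygon is shorter by $2h$, and any filling of it together with the rectangle fills the old one.

Suppose $N>0$. We first choose a starting point. The function
\[
t\mapsto t-6D\cdot\#\{-\text{ marks in }(0,t]\}
\]
increases over each circuit. Hence there is a $-$ mark after which the $j$-th $-$ mark is at distance at least $6Dj$, for every $j$. The next mark is a $+$, and we start there. The $j$-th $-$ mark is then at distance at least $5Dj$ from the start.

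Go once around the polygon. At each $-$ mark $p$ perform the move, with $y',y$ the last two $+$ marks behind $p$. We must check that there is always room for it. Call the arcs between consecutive $+$ marks behind us \emph{sides}. Let $u$ be the distance back to the last $+$ mark, and put
\[
E=u+\sum_{\text{sides }\sigma}\max(|\sigma|-D,0).
\]
Advancing to a $+$ mark does not increase $E$. If the next mark is $-$, then $h\leq u+D$. The move turns the last side into the new $u$ and only shortens or deletes other sides, so $E$ becomes at most $E-u+D$.

Since $E\geq u\geq0$ throughout, it follows that $E\leq Dj$ after $j$ moves and that the heights of the first $j$ moves satisfy $h_1+\cdots+h_j\leq2Dj$. When we reach the $j$-th $-$ mark, the path behind us therefore has length at least
\[
5Dj-2(h_1+\cdots+h_{j-1})\geq 2h_j+Dj.
\]
So $y'$ exists. Since $w\leq D+E\leq Dj$, so does $p^*$.

We end with a polygon of length $\ell'\geq\ell-4DN\geq0.99\ell$ with only $+$ marks, spaced at most $D(N+1)\leq\ell/1000$ apart. Choose five marks cutting it into arcs whose lengths $s_j$, $j\in\mathbb Z/5$, are within $\ell/1000$ of $\ell'/5$. The equations $s_j=p_{j-1}+p_{j+1}$ have a solution in which each $2p_j$ is a sum of three of the $s_i$ minus the other two. Thus the $p_j$ are positive half-integers. Five rectangles of sizes $p_j\times p_{j+1}$, glued cyclically around a common vertex, give a filling.
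\end{proof}

\section{Rare turns and square complexes}

This section proves the following theorem. Allowing varying lengths lets it cover the usual variants of the few-relator model.

\begin{theorem}\label{thm:build}
Let $r_1,\ldots,r_m$ be independent, uniformly random cyclically reduced words of prescribed lengths in $[L/2,L]$, where $\log m\leq L^{1/3}(\log L)^{-9}$. Then w.o.p.\ $\langle S\mid r_1,\ldots,r_m\rangle$ is the fundamental group of a compact nonpositively curved square complex.
\end{theorem}

Let $\tau$ be the least even integer with $q^\tau\geq L^{2/3}$, and set
\begin{gather*}
M=\lceil L^{1/3}(\log L)^{-8}\rceil,\qquad T=\lceil L^{1/3}(\log L)^{-5}\rceil,\qquad B=\lceil q^\tau(\log L)^2\rceil,\\
A=\lceil q\tau\log q\rceil,\qquad P=(A+2\tau+1)(M+1).
\end{gather*}
Both $\tau$ and $A$ are of order $\log L$, and $\log(mL)=o(M)$.

\subsection{A change of basis}

Replace the generator $a$ by $\alpha=ab^\tau$, and let $r_i'$ be the cyclically reduced word representing $r_i$ in the new basis. A \emph{gap} of $r_i$ is the possibly empty word between two cyclically consecutive letters $a^{\pm1}$. A gap $w$ between $a^\delta$ and $a^\epsilon$ becomes the reduced form of
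\begin{equation}\label{eq:gap}
w'=b^{-\tau[\delta=1]}\,w\,b^{\tau[\epsilon=-1]},
\end{equation}
lying between $\alpha^\delta$ and $\alpha^\epsilon$. Here a bracket equals $1$ if its condition holds and $0$ otherwise. When $\delta=-\epsilon$ the word $w'$ is conjugate to $w\neq1$, so no letters $\alpha^{\pm1}$ cancel. Each gap changes length by at most $2\tau$, and $|r_i'|\geq|r_i|/(\tau+1)$.

\begin{definition}
A \emph{corner} of $r_i'$ is the midpoint of an occurrence of $(\alpha\alpha)^{\pm1}$. Corners correspond to occurrences of $(ab^\tau a)^{\pm1}$ in $r_i$. A gap of $r_i$ is \emph{long} if it has length at least $A$ or contains $b^{\pm\tau/2}$. A corner is \emph{good} if none of the $3P$ gaps on either side of its own gap is long, and \emph{bad} otherwise.
\end{definition}

The gap of a corner is long. So in $r_i'$ a good corner is at distance at least $3P$ from every other corner. Cut each $r_i$ into \emph{blocks} with lengths in $[B,2B]$, and call a block \emph{empty} if it does not contain $ab^\tau a$.

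\begin{lemma}\label{lem:generic}
W.o.p.\ no word of length $M$ occurs twice in the cyclic words $r_i^{\pm1}$, and every relator has fewer than $T$ empty blocks and fewer than $6T$ bad corners.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:pieces}. Since $\log m=o(T)$, it suffices to show that each of the others fails for a given relator with probability at most $2e^{-T}$.

Given the preceding letters, a block is empty with probability at most
\[
(1-q^{-\tau-3})^{\lfloor B/(\tau+3)\rfloor}\leq L^{-c}.
\]
There are $T$ empty blocks with probability at most $2\big(eL^{1-c}/(BT)\big)^T$. This is small enough because $L/(BT)\leq(\log L)^3$.

Next, call an occurrence of $b^{\pm\tau/2}$, or of a word of length $A$ without letters $a^{\pm1}$, a \emph{witness}. Given the preceding letters, a witness starts at a given position with probability at most $Cq^{-\tau/2}$. A bad corner has a witness within distance $W=4P(A+1)$, lying in the next long gap on one side. If there are $6T$ bad corners, we can choose $T$ such pairs with all $2T$ gaps distinct. This has probability at most
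\[
2\,\frac{(CLW)^T}{T!}\,q^{-3\tau T/2}\leq2\Big(\frac{CW}{T}\Big)^T,
\]
and $W/T\leq C/\log L$.
\end{proof}

From now on assume the conclusion of Lemma~\ref{lem:generic}.

\begin{lemma}\label{lem:disc}
Each $r_i'$ bounds a tiled disc $D_i$ with angle $\pi/2$ at good corners, $3\pi/2$ at bad corners and $\pi$ at all other boundary points. The disc contains pairwise disjoint $P\times P$ squares, one at each good corner.
\end{lemma}

\begin{proof}
There are more than $T$ blocks, so $r_i'$ has corners. They cut it into sides. Attach a rectangle of height $P$ along each side. At a bad corner insert a $P\times P$ square between the two rectangles, and at a good corner let the two rectangles overlap in a $P\times P$ square. The result is an annulus. Its inner boundary has one corner for each corner of $r_i'$. The angle of the annulus there is $3\pi/2$ for a good corner and $\pi/2$ for a bad one. Mark these points $+$ and $-$ respectively. It suffices to fill this marked polygon.

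A side with a good end has length at least $3P$ and loses at most $2P$ on passing to the inner boundary. So the inner boundary has length $\ell\geq L/(6\tau+6)$. Put $D=10(\tau+1)B$. If a side corresponds to an arc of $r_i$ containing exactly $j$ whole blocks, then these blocks are empty, and the inner side has length at most
\[
(2\tau+1)(2j+4)B+2P\leq(j+1)D.
\]
Thus by adding fewer than $T$ further $-$ marks, which only strengthens the requirements on a filling, we can make all consecutive marks at most $D$ apart. There are now fewer than $7T$ marks $-$, while $\ell/D\geq cL^{1/3}(\log L)^{-4}$. Lemma~\ref{lem:fill} applies.
\end{proof}

\subsection{Gluing the discs}

Let $Z$ be the rose on the new basis. Attaching the discs $D_i$ to $Z$ produces short cycles in the link, because all corners lie over the same turn, the one joining the two ends of $\alpha$. We remove these cycles by identifying parts of the corner squares.

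From a good corner $\kappa$ read $P$ letters along the relator in each direction. This gives two reduced words, the \emph{rays} $\lambda_\kappa$ and $\rho_\kappa$, beginning with $\alpha^{-1}$ and $\alpha$ respectively. Let $\Lambda$ be the tree of prefixes of the words $\lambda_\kappa$, taken over all good corners of all relators. Define $R$ in the same way from the $\rho_\kappa$. Each tree has a root $o$ of valence one and immerses in $Z$.

\begin{lemma}\label{lem:rays}
Distinct good corners have distinct rays $\lambda_\kappa$ and distinct rays $\rho_\kappa$. At no vertex of $\Lambda$ or $R$ do both ends of $\alpha$ occur among the incident half-edges.
\end{lemma}

\begin{proof}
The gaps met by a ray are not long, so a ray contains more than $M$ letters $\alpha^{\pm1}$. By \eqref{eq:gap}, two equal rays would give a word of length $M$ occurring twice in the $r_i^{\pm1}$.

A ray passes through no corner. So if both ends of $\alpha$ occur at a vertex, then two rays have a common prefix, after which one reads $\alpha$ and the other reads $\alpha^{-1}$. Let $w$ and $\tilde w$ be the gaps of the original relators that end at these two letters. They follow the same letter $a^\delta$ and have the same image under \eqref{eq:gap}, so $w=\tilde wb^\tau$. Hence one of them ends in $b^{\pm\tau/2}$. This contradicts the goodness of the corners.
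\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:build}]
Let $Q=\Lambda\times R$. Attach $Q$ to $Z$ along the axes $\Lambda\times\{o\}$ and $\{o\}\times R$, and attach each $D_i$ to $Z$ along $r_i'$. Identify the $P\times P$ square at each good corner $\kappa$ with $[o,\lambda_\kappa]\times[o,\rho_\kappa]\subset Q$. After subdividing we obtain a compact square complex $Y$. The product $Q$ deformation retracts onto its axes, and what remains of $D_i$ is a disc attached along a loop homotopic to $r_i'$. So $\pi_1Y$ is the required group.

We check the links. Those at points outside $Z\cup Q$ lie in a single tiled disc. At the midpoint of an edge of $Z$, the link consists of two points joined by arcs of length $\pi$.

At a vertex of $Q$ off the axes, the link in $Q$ is a complete bipartite graph. The rest of a disc meets $Q$ along the paths $\{\lambda_\kappa\}\times[o,\rho_\kappa]$ and $[o,\lambda_\kappa]\times\{\rho_\kappa\}$. By Lemma~\ref{lem:rays} these are disjoint for distinct $\kappa$, so at most one arc is added to the link. At $(\lambda_\kappa,\rho_\kappa)$ it has length at least $3\pi/2$ and joins the ends of the only edge. Elsewhere it has length at least $\pi$ and joins two vertices on the same side of the bipartition. No short cycle appears.

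The link at the vertex of $Z$ is obtained from the $2n$ half-edges of $Z$ by attaching the following trees. The leaves of each tree go to distinct half-edges.
\begin{enumerate}
\item One edge joining the two ends of $\alpha$, coming from $(o,o)\in Q$.
\item For each bad corner, an arc of length $3\pi/2$.
\item For each boundary vertex of a disc that is not a corner and lies in no corner square, an arc of length $\pi$.
\item For each vertex $v\neq o$ of $\Lambda$ or $R$, a star with legs of length $\pi/2$ leading to the half-edges at $v$. If $v$ is a leaf, the disc adds a second leg, leading to the next letter of the relator.
\end{enumerate}
No tree of type 3 or 4 meets both ends of $\alpha$. This follows from Lemma~\ref{lem:rays} and the fact that every occurrence of $(\alpha\alpha)^{\pm1}$ is a corner. A cycle passes through at least two trees, and spends at least $\pi$ in each of them except the edge of type 1. If it uses that edge, then it either uses an arc of type 2 or passes through at least two other trees. In every case it has length at least $2\pi$.
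\end{proof}

\section{Disjoint translates of halfspaces}

We turn to obstructions. The constant in the next lemma does not depend on the action, and this is essential later.

\begin{lemma}\label{lem:facing}
For all $k,N$ there is a constant $C(k,N)$ with the following property. Suppose the free group $\langle a,b\rangle$ acts without inversions on a $\CAT$ cube complex $X$ of dimension at most $k$, and no nontrivial word of length at most $C(k,N)$ fixes a point. Then there is a hyperplane each of whose halfspaces has $N$ pairwise disjoint translates by words of length at most $C(k,N)$.
\end{lemma}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $k$ and $N$. We induct on $k$. The case $k=0$ is vacuous.

Suppose two words of bounded length generate a free group of rank two and preserve a halfspace. Apply the inductive hypothesis to their action on its hyperplane $K$. The hyperplanes of $K$ are its intersections with hyperplanes of $X$, and two of them cross in $K$ if they cross in $X$. So disjoint halfspaces of $K$ come from disjoint halfspaces of $X$, and the lemma follows. We may therefore assume that there are no two such words.

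\textbf{Step 1: A word with large displacement.} We use the growth of displacement in $\CAT$ spaces, as in Breuillard and Fujiwara \cite{BF}. Let
\[
\mu=\inf_y\max(|y-ay|,|y-by|).
\]
Since $a$ translates along a combinatorial geodesic, $\mu\geq1/\sqrt k$. So there is a vertex $x$ with $d(x,ax),d(x,bx)\leq D$, where $D=4k^{3/2}\mu$.

Let $c_j$ and $\varrho_j$ be the circumcentre and circumradius of $\{gx:|g|\leq j\}$. By strong convexity of the squared distance,
\[
|c_{j+1}-sc_j|^2\leq\varrho_{j+1}^2-\varrho_j^2\qquad\text{for }s\in\{1,a,b\}.
\]
Hence $\mu^2\leq4(\varrho_{j+1}^2-\varrho_j^2)$, and $\varrho_j\geq\mu\sqrt j/2$. Thus any bounded multiple of $D$ is exceeded by $d(x,wx)$ for some word $w$ of bounded length.

Let $T$ bound the lengths of the words $g_i,v_i,u_i$ introduced below, and let $\Delta=TD$. Write $\rho(J)=d(x,J)$ for a halfspace $J$. Words of length at most $T$ change $\rho$ by at most $\Delta$. Put $\theta_j=(4k+4-j)\Delta$.

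By Dilworth's theorem, the halfspaces containing $wx$ and not $x$ include a chain of length at least $d(x,wx)/k$. For suitable $w$ of bounded length, the middle member $\kappa$ of this chain satisfies $\rho(\kappa)\geq\theta_0$ and $\rho(w^{-1}\kappa^c)\geq\theta_0$. It now suffices to show that every halfspace $\kappa_0$ with $\rho(\kappa_0)\geq\theta_0$ has $N$ disjoint translates by words of length at most $T$.

\textbf{Step 2: Removing crossings.} Say that a halfspace $J$ is in the \emph{$j$-th band} if $|\rho(J)-3j\Delta|\leq\Delta$. For $j=1,\ldots,k$ in turn, try to choose crossing halfspaces $B_j,\kappa_j\supseteq\kappa_{j-1}$ with $B_j$ in the $j$-th band and $\rho(\kappa_j)\geq\theta_j$.

Every halfspace $J\supseteq\kappa_j$ with $\rho(J)>\rho(B_j)$ crosses $B_j$. Indeed, $J$ meets both $B_j$ and $B_j^c$, the vertex $x$ lies in neither $J$ nor $B_j$, and $B_j\not\subseteq J$. If all $k$ choices were possible, then $B_1,\ldots,B_k,\kappa_k$ would pairwise cross. So some choice $j$ is impossible.

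Put $\kappa=\kappa_{j-1}$, and call $J$ \emph{deep} if $J\supseteq\kappa$ and $\rho(J)\geq\theta_j$. Then $\rho(\kappa)\geq\theta_j+\Delta$, and
\begin{equation}\label{eq:band}
\text{a halfspace in the $j$-th band that contains $\kappa$ contains every deep halfspace.}
\end{equation}
Since $\kappa\supseteq\kappa_0$, it suffices to find $N$ disjoint translates of $\kappa$.

\textbf{Step 3: Nested translates are impossible.} The words $g_i=a^iba^{-i}$ are freely independent, and the halfspaces $g_i\kappa$ miss $x$. By Ramsey's theorem, among a bounded number of them there are either $N$ pairwise disjoint ones or three nested ones. Suppose that $g\kappa\supseteq g'\kappa\supseteq g''\kappa$ for three distinct words among the $g_i$. Then $v_1=g'^{-1}g$ and $v_2=g''^{-1}g'$ are freely independent and satisfy $v_i\kappa\supseteq\kappa$.

For deep $J$, let $\rho'(J)$ be the number of halfspaces $J'\supseteq J$ with $\rho(J')>3j\Delta$. For $v\in\{v_1,v_2\}$ we have
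\[
\rho'(vJ)-\rho'(J)=\sum_{J'\supseteq J}\big([\rho(vJ')>3j\Delta]-[\rho(J')>3j\Delta]\big).
\]
Only halfspaces in the $j$-th band contribute, so by \eqref{eq:band} the sum does not depend on $J$. Consider the words $u_i=v_1^iv_2v_1^{2k-i}$ for $0\leq i\leq2k$. Their suffixes, as words in $v_1,v_2$, send $\kappa$ to deep halfspaces. Therefore all the $u_i\kappa$ have the same value of $\rho'$.

Distinct deep halfspaces with the same value of $\rho'$ are neither nested nor disjoint, so they cross. Hence there are at most $k$ distinct halfspaces $u_i\kappa$, and $u_i\kappa=u_{i'}\kappa=u_{i''}\kappa$ for three distinct indices. The words $u_i^{-1}u_{i'}$ and $u_i^{-1}u_{i''}$ preserve $\kappa$. They are freely independent because the $v_1^iv_2v_1^{-i}$ are. This is the case excluded at the start.
\end{proof}

\section{Progressing words}

\subsection{Splitting a set of words}

The next lemma supplies the square root mentioned in the introduction.

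\begin{lemma}\label{lem:split}
Let $\mathcal C$ be a set of $fq^\ell>0$ reduced words of length $\ell\geq1$, and put $\delta=\frac12\sqrt{f/(q\ell)}$. There are an integer $j$ and a random word $w=w_1w_2\in\mathcal C$ with $|w_1|=j$ such that each of $w_1,w_2$ takes any given value $v$ with probability at most $\delta^{-1}q^{-|v|}$.
\end{lemma}

\begin{proof}
For $0\leq j\leq\ell$, view the words of $\mathcal C$ as the edges of a bipartite graph, each joining its prefix of length $j$ to the complementary suffix. Give a vertex $v$ the weight $q^{-|v|}$. By the max-flow min-cut theorem, it suffices to find $j$ for which every vertex cover has weight greater than $\delta$.

Suppose instead that for each $j$ there is a cover of weight at most $\delta$, consisting of a set $U_j$ of prefixes and a set $V_j$ of suffixes. Since $\delta<1$, we have $U_0=V_\ell=\emptyset$. For $w\in\mathcal C$, let $j\geq1$ be least such that the prefix of length $j$ lies in $U_j$. The suffix of length $\ell-j+1$ then lies in $V_{j-1}$, and these two words determine $w$. Thus
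\[
fq^\ell\leq\sum_{j=1}^\ell|U_j||V_{j-1}|\leq\ell\delta^2q^{\ell+1}=fq^\ell/4,
\]
a contradiction.
\end{proof}

\subsection{Chains of halfspaces}

Set $C_0=C(2,100)$, as in Lemma~\ref{lem:facing}, and put
\[
B_1=\lceil(\log L)^2\rceil,\qquad B_2=\lceil L^{1/3}(\log L)^7\rceil.
\]
For each $B\in\{B_1,B_2\}$ fix integers $0=t_0<t_1<\cdots<t_J=L$ whose consecutive differences lie in $[B,2B]$, and put $t_{J+1}=L$. The \emph{$j$-th block} is the interval $(t_{j-1},t_j]$.

\begin{proposition}\label{prop:events}
Suppose $F$ acts on a $\CAT$ square complex $X$ and no nontrivial word of length at most $C_0$ fixes a point. If $L$ is large in terms of $n$ alone, then for some $B\in\{B_1,B_2\}$ there are sets $E_1,\ldots,E_J$ of reduced words of length $L$ such that:
\begin{enumerate}
\item membership in $E_j$ depends only on the letters in blocks $j-1$, $j$ and $j+1$;
\item $\Prob(E_j)\leq L^{-2/3}(\log L)^7$;
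\item a word lying in none of the $E_j$ acts nontrivially on $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Subdivide $X$ and fix a vertex $x$. Lemma~\ref{lem:facing} gives a hyperplane $H$ with halfspaces $\kappa_\pm$ and words $u_{\sigma,i}$ of length at most $C_0$, for $\sigma=\pm$ and $1\leq i\leq100$, such that for each $\sigma$ the halfspaces $u_{\sigma,i}^{-1}\kappa_{-\sigma}$ are pairwise disjoint.

Let $r$ be a reduced word of length $L$, with prefixes $g_t$. The \emph{gates at time $t$} are the halfspaces
\[
h(t,\sigma,i)=g_tu_{\sigma,i}^{-1}\kappa_\sigma.
\]
For fixed $t$ and $\sigma$, any vertex lies in $h(t,\sigma,i)$ for all but at most one $i$. A gate in block $j$ is \emph{forward} if it contains both $g_{t_j}x$ and $g_{t_{j+1}}x$. A halfspace \emph{faces away} from a hyperplane $e$ if it is contained in one of the halfspaces of $e$. It faces away from the vertex $x$ if it does not contain $x$. Any hyperplane not crossing $e$ has a halfspace facing away from $e$.

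The \emph{targets} for block $j\geq2$ are the hyperplanes of the gates in block $j-1$. The only target for block $1$ is $x$. Let $E_j$ be the event that, for some target $e$, no forward gate in block $j$ faces away from $e$. Property 1 holds by equivariance.

If no $E_j$ occurs, we can successively choose forward gates $h_j$ in block $j$ such that $x\notin h_1$ and $h_{j+1}$ faces away from the hyperplane of $h_j$. Both $h_j$ and $h_{j+1}$ contain $g_{t_{j+1}}x$, so $h_{j+1}\subseteq h_j$. Then $rx\in h_J\subseteq h_1$ and $rx\neq x$. This proves property 3.

For property 2, let $f_\ell q^\ell$ be the number of reduced words $w$ of length $\ell$ such that $wH$ crosses $H$. We distinguish two cases. In each we specify $B$, a notion of \emph{admissible} halfspace for a target $e$, and an auxiliary random reduced word $p$, independent of $r$.

\textbf{Case 1:} $f_\ell\leq L^{-2/3}$ for all $\ell\leq5B_1$. Let $B=B_1$. A halfspace is admissible if it faces away from $e$ or its hyperplane crosses $e$. Let $p$ be uniformly random of length $C_0+3$. Put $K=1$ and $\Lambda=2C_0+3$.

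\textbf{Case 2:} $f_\ell>L^{-2/3}$ for some $\ell\leq5B_1$. Let $B=B_2$. A halfspace is admissible if it faces away from $e$. Apply Lemma~\ref{lem:split} to the words of length $\ell$ with $wH$ crossing $H$, obtaining a random word $w_1w_2$. Choose a letter $s$ uniformly and independently. By a fixed rule, choose a reduced word $z_0$ of length $C_0+3$ beginning with $s$ such that $z_0w_1^{-1}$ and $z_0w_2$ are reduced. Let $p$ be either of these two words, each with probability $\frac12$. Put $K=\delta^{-1}q^{C_0+3}$ and $\Lambda=\ell+2C_0+3$.

In Case 2 the hyperplanes $z_0w_1^{-1}H$ and $z_0w_2H$ cross. Since $\dim X\leq2$, no hyperplane crosses both of them.

In either case choose $\sigma$ and $i$ uniformly and independently, and let $z$ be the reduced form of $pu_{\sigma,i}$. We have arranged the following.
\begin{enumerate}
\item[(a)] $\Prob(p=v)\leq Kq^{-|v|}$ for every $v$, and $|z|\leq\Lambda$.
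\item[(b)] The words $p$ and $z$ have the same first letter, which is uniformly distributed.
\item[(c)] For every $g\in F$ and every target $e$, the halfspace $gp\kappa_\sigma$ is admissible with probability at least $\frac14$, even given the first letter of $p$.
\end{enumerate}
If $r$ reads $z$ from time $t$ to time $t'$, then $h(t',\sigma,i)=g_tp\kappa_\sigma$.

Fix a target $e$ for block $j$, specified by its indices. It is determined by the letters of $r$ before that block. Writing $\mathbb E'$ for expectation over the auxiliary choices only, define
\begin{align*}
X_t&=\mathbb E'\big(q^{|z|}\,[r\text{ reads $z$ starting at time $t$}]\,[g_tp\kappa_\sigma\text{ is admissible}]\big),\\
Z_t&=\mathbb E'\big(q^{|z|}\,[r\text{ reads $z$ ending at time $t$}]\,[h(t,\sigma,i)\text{ is not forward}]\big).
\end{align*}
We use $X_t$ for $t_{j-1}<t\leq t_j-\Lambda$ and $Z_t$ for $t_{j-1}<t\leq t_j$. For fixed $\sigma$ and $i$ the word $z$ determines $p$. So by (a) both variables lie in $[0,\Lambda Kq^{C_0}]$.

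Condition on the letters of $r$ up to time $t$. Unless the first letter of $z$ cancels the last of these letters, $r$ goes on to read $z$ with probability $q^{-|z|}$. By (b) and (c), the conditional expectation of $X_t$ is at least $\frac34\cdot\frac14=\frac3{16}$.

Now condition instead on the letters after time $t$. They determine which gates at time $t$ are forward, and for each $\sigma$ at most two are not. The preceding letters spell $z$ with probability at most $q^{-|z|}$. So the conditional expectation of $Z_t$ is at most $\frac1{50}$.

Split the times into residue classes modulo $\Lambda$. Apply the multiplicative Chernoff bound for adapted sequences within each class, forwards in time for $X_t$ and backwards for $Z_t$. Since $\Lambda=o(B)$, we obtain
\[
\sum_tX_t\geq\frac{t_j-t_{j-1}}{10}>\frac{t_j-t_{j-1}}{20}\geq\sum_tZ_t
\]
except with probability $2\Lambda\exp(-cB/(\Lambda^2K))$. Each occurrence counted on the left is counted with the same weight on the right, unless its gate is forward. So the inequality yields an admissible forward gate in block $j$.

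In Case 1 we have $\Lambda^2K\leq C$, and in Case 2 we have $\Lambda^2K\leq CL^{1/3}(\log L)^5$. In both cases $B/(\Lambda^2K)\geq c(\log L)^2$. There are at most $CB$ targets. Hence, except with probability $L^{-1}$, every target has an admissible forward gate. This proves property 2 in Case 2.

In Case 1 we must also bound the probability that a gate in block $j-1$ crosses a gate in block $j$. For a given pair of gates, this means that $wH$ crosses $H$, where
\[
w=u_{\sigma,i}\,g_t^{-1}g_{t'}\,u_{\sigma',i'}^{-1}.
\]
The word $w$ has length at most $5B_1$ and takes any value $v$ with probability at most $q^{2C_0-|v|}$. Summing over $v$ and over the pairs of gates gives the bound
\[
CB_1^2\sum_{\ell\leq5B_1}f_\ell\leq CL^{-2/3}(\log L)^6.
\]
When there is no such crossing, every admissible gate faces away from its target. Property 2 follows.
\end{proof}

\begin{proof}[Proof of Main Theorem]
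Suppose $\log m\leq L^{1/3}(\log L)^{-9}$. W.o.p.\ the cyclic reductions of all relators have length at least $L/2$. Condition on their lengths and apply Theorem~\ref{thm:build}. The universal cover of the resulting complex is a $\CAT$ square complex on which $G$ acts freely and cocompactly.

Suppose $\log m\geq L^{1/3}(\log L)^9$. For an action as in Proposition~\ref{prop:events}, let $\mathcal L$ be the language of reduced words of length $L$ lying in no $E_j$. Conditioning on the letters outside blocks $j-1,j,j+1$ multiplies the probability of $E_j$ by at most $4$. So the Lov\'asz local lemma, in its conditional form \cite[\S5.1]{AS}, shows that a random reduced word lies in $\mathcal L$ with probability at least
\[
\big(1-8L^{-2/3}(\log L)^7\big)^{L}\geq\theta,\qquad\text{where }\theta=\exp\big(-CL^{1/3}(\log L)^7\big).
\]

The language $\mathcal L$ is determined by $B$ and by at most $L$ sets of words of length at most $6B_2$. As the action varies, at most $\exp(CLq^{6B_2})$ languages therefore arise. The probability that one of them contains no relator is at most $\exp(CLq^{6B_2}-\theta m)$, which tends to $0$.

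Thus w.o.p., whenever $F$ acts on a $\CAT$ square complex and no nontrivial word of length at most $C_0$ fixes a point, some relator acts nontrivially. Such an action cannot factor through $G$.

Finally, suppose also that $m\leq q^{L/20}$. W.o.p.\ the cyclic reductions of the relators have length at least $0.89L$, and by Lemma~\ref{lem:pieces} no word of length $\lceil0.11L\rceil$ occurs twice in them. The presentation then satisfies $C'(1/6)$ and no relator is a proper power. So $G$ is torsion-free, and by Greendlinger's lemma no nontrivial reduced word of length at most $C_0$ is trivial in $G$ \cite[Chapter V]{LS}. In every action of $G$ on a $\CAT$ square complex, an element of infinite order therefore fixes a point, and the action is not proper.
\end{proof}

\end{document}
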